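\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\X}{\mathbf{X}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
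\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Essential conformal groups of sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the Lichnerowicz problem for equiregular sub-Riemannian manifolds, compact or not. If the conformal group of such a manifold preserves no metric in the conformal class, then the manifold is conformally diffeomorphic to a Carnot group or to the boundary of a symmetric space of rank one. This extends results of Ferrand, Obata, Schoen and Frances to structures of any step, whose tangent groups may vary from point to point. The corresponding statements for sub-Finsler structures and for strongly pseudoconvex almost CR structures follow.
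\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article deals with the sub-Riemannian form of a conjecture of Lichnerowicz. The question is to find all sub-Riemannian manifolds whose conformal symmetries cannot be made isometric by a change of scale. We answer it for equiregular structures, and then for two other geometries which have an underlying sub-Riemannian conformal structure. We begin with the setting and the known cases.

\subsection{General context}

Let $M$ be a connected manifold and let $H \subset TM$ be a subbundle with a Euclidean metric $g$. Put $H^1=H$ and $H^{k+1}=H^k+[H,H^k]$. The sub-Riemannian manifold $(M,H,g)$ is \textit{equiregular} if each $H^k$ has constant rank and $H^m=TM$ for some $m$. The least such $m$ is the \textit{step}. A diffeomorphism $f$ is \textit{conformal} if it preserves $H$ and $f^*g=\lambda_f^2\, g$ for a positive function $\lambda_f$. These diffeomorphisms form a group $\Conf(M)$.

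\begin{definition}
A subgroup of $\Conf(M)$ is \textit{inessential} if it preserves $\varphi^2 g$ for some smooth function $\varphi>0$, and \textit{essential} if there is no such function.
\end{definition}

Two families of manifolds have an essential conformal group. The first consists of the \textit{Carnot groups}: simply connected Lie groups with a graded Lie algebra $\n=\n_1\oplus\dots\oplus\n_m$ generated by $\n_1$, endowed with the left-invariant structure given by an inner product on $\n_1$. The second consists of the boundaries at infinity of the real, complex, quaternionic and octonionic hyperbolic spaces, with their invariant conformal structures. We call them \textit{rank one spheres}. In both families there are conformal maps $f$ with a fixed point at which $\lambda_f\neq 1$.

When $H=TM$, Lichnerowicz's conjecture says that the round sphere is the only compact example. It was proved by Obata and Ferrand \cite{obata,ferrand71}. Ferrand \cite{ferrand96} and Schoen \cite{schoen} later showed that Euclidean space is the only non-compact one. Schoen also treated strongly pseudoconvex CR manifolds. Frances \cite{frances} extended these results to all regular parabolic geometries of rank one, which include the quaternionic contact structures. Joo and Lee \cite{joo_lee} considered contact sub-Riemannian structures, and obtained Schoen's theorem for almost CR manifolds of dimension $5$ and $7$. For Carnot groups themselves, the local conformal maps were determined by Cowling and Ottazzi \cite{cowling_ottazzi}.

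These proofs rest on a Yamabe-type equation, on Riemannian potential theory, or on a Cartan connection with a fixed model. A general equiregular structure has no fixed model. It has a tangent Carnot group at each point, and these groups need not be isometric to each other. This already happens for contact structures in dimension $5$. As far as we know, the problem had remained open in this generality.

\subsection{Classification of essential structures}

Our main result says that the two families above are the only examples.

\begin{theorem}
\label{thm:main}
Let $(M,H,g)$ be a connected equiregular sub-Riemannian manifold of dimension at least $2$. If $\Conf(M)$ is essential, then $M$ is conformally diffeomorphic to a Carnot group or to a rank one sphere. In all other cases, $\Conf(M)$ acts properly on $M$.
\end{theorem}

\begin{corollary}
If $M$ is compact and is not a rank one sphere, then $\Conf(M)$ is compact and is the isometry group of a metric in the conformal class. This applies to every compact structure of step at least $3$, and to every compact structure with two non-isometric tangent groups.
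\end{corollary}

\begin{remark}
Equiregularity is necessary. On $\{|z|^2+|w|^4=1\}\subset\C^2$, the complex tangent distribution is bracket generating, and the complex structure gives it a conformal class of metrics. It is a contact distribution only outside the circle $\{w=0\}$. For $|a|<1$, the maps
\begin{align*}
(z,w)\mapsto\left(\frac{z-a}{1-\bar a z},\ \frac{(1-|a|^2)^{1/4}}{(1-\bar a z)^{1/2}}\,w\right)
\end{align*}
are conformal. They do not form an equicontinuous family, so the conformal group is essential.
\end{remark}

\subsection{Sub-Finsler and almost CR structures}

A \textit{sub-Finsler structure} is a field of norms $F$ on $H$, smooth outside the zero section. Its conformal maps are the diffeomorphisms which preserve $H$ and multiply $F$ by a function. A \textit{strongly pseudoconvex almost CR structure} is a contact distribution $H=\ker\theta$ with an endomorphism $J$ such that $J^2=-\id$ and $d\theta(v,Jv)>0$ for non-zero $v\in H$. No integrability condition is imposed on $J$.

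\begin{theorem}
\label{thm:other}
Let $M$ be a connected manifold of dimension at least $3$.
\begin{enumerate}
\item Let $(H,F)$ be an equiregular sub-Finsler structure whose conformal group preserves no smooth positive multiple of $F$. Then $M$ is conformally diffeomorphic to a Carnot group with a left-invariant norm, or to a rank one sphere with its standard structure.
\item Let $(H,J)$ be a strongly pseudoconvex almost CR structure whose automorphism group preserves no contact form defining $H$. Then $M$ is isomorphic to a Heisenberg group with a left-invariant structure, or to the standard CR sphere.
\end{enumerate}
\end{theorem}

For $H=TM$, point (1) is due to Matveev, Rademacher, Troyanov and Zeghib \cite{mrtz}, see also \cite{matveev_troyanov}. Point (2) removes the restriction on the dimension in \cite{joo_lee}.

\subsection{Origin of the method}

One step of our proof, in Section \ref{s:proof}, adapts a pointwise map used by Pecastaing \cite{pecastaing} for solvable groups acting on closed Lorentzian manifolds. He first tries to renormalize the metric. At a point where this fails, he maps the Lie algebra of conformal vector fields into the model algebra $\so(2,n)$. The position of the nilradical in the model then reveals a singularity of order $2$, which forces flatness on an open set. His pointwise map comes from the Cartan connection, and is controlled by the embedding theorem of \cite{bfm}.

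Neither of these two tools is available here. We define the pointwise map by leading terms of weighted Taylor series, as in Tanaka's theory \cite{tanaka}, and the model algebra depends on the point. This map gives flatness at the one point which the dynamics does not control.

Several other ideas are borrowed. The use of conformal capacity is Ferrand's, and the estimate for continua comes from Heinonen and Koskela \cite{heinonen_koskela}. The choice of scale in Section \ref{s:inessential} is Zalcman's \cite{zalcman}. The identification of a punctured space with one of its tangents appears, for quasi-M\"obius actions, in the work of Bonk and Kleiner \cite{bonk_kleiner}. Our main technical contribution is Proposition \ref{prop:smooth}, which upgrades uniform convergence of conformal maps to smooth convergence without any regularity theory for the $Q$-Laplacian.

\subsection{Organization of the article}

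Section \ref{s:known} collects the results that we quote. In Section \ref{s:inessential}, we estimate the jets of conformal maps and deduce that equicontinuous groups are inessential. In Section \ref{s:essential}, we show that if the group is not equicontinuous, then the complement of at most one point embeds conformally in a Carnot group. Section \ref{s:proof} deals with the remaining point and concludes the proofs of both theorems.

\subsection{Notations and conventions}

All structures and all conformal maps are $C^\infty$. We do not discuss $1$-quasiconformal homeomorphisms, whose smoothness is a separate question (see \cite{cclo}). We put $n=\dim M$. For $n=2$ the structure is Riemannian and Theorem \ref{thm:main} follows from the uniformization theorem, so \textit{we assume $n\geq3$}.

We write $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its balls and $\nabla$ for the horizontal gradient. The \textit{cometric} is $\sigma=\sum X_i\otimes X_i$, where $(X_i)$ is an orthonormal frame of $H$. A map $f$ is conformal if and only if $Df\,\sigma\,{}^t\!Df=\lambda_f^2\,\sigma\circ f$. A vector field $V$ is conformal if and only if $\Lie_V\sigma+\mu\sigma=0$ for some function $\mu$.

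We denote by $\hat M$ the one-point compactification of $M$, or $M$ itself if it is compact, and we fix a distance $\hat d$ on it. A group of diffeomorphisms is \textit{equicontinuous} if it is equicontinuous at every point as a family of maps $M\to\hat M$.

\section{Tangent groups and other known results}
\label{s:known}

\subsection{Nilpotent approximation}

For $1\leq a\leq n$, the \textit{weight} $w_a$ is the least $k$ such that $H^k$ has rank at least $a$. Put $Q=\sum w_a$ and $\delta_r(t)=(r^{w_1}t_1,\dots,r^{w_n}t_n)$. A local frame $(Z_1,\dots,Z_n)$ is \textit{adapted} if its fields of weight at most $k$ span $H^k$ for all $k$, and those of weight $1$ are orthonormal. Such a frame defines charts
\begin{align*}
\kappa_x(t)=\exp(t_1Z_1+\dots+t_nZ_n)(x),\qquad \kappa_{x,r}=\kappa_x\circ\delta_r .
\end{align*}
The frame $(r^{w_a}Z_a)$ is adapted to $r^{-2}g$, and $\kappa_{x,r}$ is its exponential chart at $x$.

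The \textit{tangent group} $N_x$ is the Carnot group with Lie algebra $\bigoplus H_x^k/H_x^{k-1}$ and inner product $g_x$. Using the frame and exponential coordinates, we identify it with $\R^n$.

A polynomial $\mu$ has \textit{degree} $k$ if $\mu\circ\delta_r=r^k\mu$. A polynomial map or vector field has degree $k$ if its $a$-th component has degree $w_a+k$ for all $a$. We denote by $|\cdot|$ a norm on each of these finite-dimensional spaces.

The following facts are classical \cite{bellaiche,jean,montgomery}. Here $K$ is a compact subset of the domain of the frame, and $x\in K$.

\begin{enumerate}
\item[(N1)] The frame $\kappa_{x,r}^*(r^{w_a}Z_a)$ depends smoothly on $(x,r)$ up to $r=0$, where it becomes the left-invariant frame of $N_x$. In particular $r^2\kappa_{x,r}^*\sigma$ has a Taylor series $\sum_{k\geq0}r^k\sigma_{x,k}$ in $r$, whose coefficients are polynomial tensors depending smoothly on $x$. The tensor $\sigma_{x,0}$ is the cometric of $N_x$.
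\item[(N2)] There is $C>0$ such that $B(x,r/C)\subset\kappa_{x,r}([-1,1]^n)\subset B(x,Cr)$ for all small $r$.
\item[(N3)] If $f$ is conformal, the Taylor series of $\kappa_{f(x)}^{-1}\circ f\circ\kappa_x$ has no term of negative degree. Its term of degree $0$ is $\delta_{\lambda_f(x)}\circ A$, where $A:N_x\to N_{f(x)}$ is an isometric isomorphism of Carnot groups.
\end{enumerate}

The map $A$ in (N3) is linear. It is an isometry for the inner products which $g$ induces on the spaces $H^k/H^{k-1}$. Hence $A$ and $A^{-1}$ stay bounded when $x$ and $f(x)$ stay in compact sets.

\subsection{Liouville's theorem for Carnot groups}

A \textit{similarity} of a Carnot group is a composition of a left translation, a dilation and an isometric automorphism.

\begin{theorem*}[\cite{cowling_ottazzi}]
Let $N$ be a Carnot group of dimension at least $3$. Then one of the following holds.
\begin{enumerate}
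\item Every conformal map between connected open subsets of $N$ is the restriction of a similarity.
\item The group $N$ is conformally the complement of a point $\infty$ in a rank one sphere $\S$. Every conformal map between connected open subsets of $N$ is the restriction of an element of the rank one group $\Conf(\S)$.
\end{enumerate}
\end{theorem*}

We put $\X_N=N$ in the first case and $\X_N=\S$ in the second, where the stabilizer of $\infty$ is the group of similarities. An element of $\Conf(\X_N)$ is determined by its restriction to any non-empty open set. So a conformal immersion of a connected open subset of $\X_N$ into $\X_N$ is the restriction of a single element of $\Conf(\X_N)$.

The Lie algebra $\g_N$ of $\Conf(\X_N)$ is the algebra of all conformal vector fields of $N$. These fields are polynomial, and $\g_N$ is graded by the degree, which takes values in $\{-m,\dots,2\}$. The part of negative degree consists of the infinitesimal left translations. It is the nilradical of the algebra of similarities. The part of positive degree is non-zero exactly in the second case.

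\subsection{Conformal energy}
\label{ss:energy}

Let $\vol$ be Popp's volume \cite{montgomery}. It is a smooth density naturally attached to $(H,g)$, and it is multiplied by $\varphi^Q$ when $g$ is multiplied by $\varphi^2$. Therefore the \textit{energy}
\begin{align*}
\E(u)=\int_M|\nabla u|^Q\,d\vol
\end{align*}
is invariant under $\Conf(M)$.

Let $u_B$ be the mean of $u$ on $B$. By (N2), small balls of radius $r$ have volume comparable to $r^Q$. Jerison's Poincar\'e inequality \cite{jerison} and H\"older's inequality then give
\begin{align}
\label{eq:poincare}
\frac{1}{\vol B}\int_B|u-u_B|\,d\vol\leq C\left(\int_B|\nabla u|^Q\,d\vol\right)^{1/Q}
\end{align}
for all small balls $B$ centered in a given compact set.

\section{Inessential actions}
\label{s:inessential}

\subsection{Jets of conformal maps}

For a vector field $V$ and a polynomial $\mu$, both of degree $k$, put
\begin{align*}
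P_{x,k}(V,\mu)=\Lie_V\sigma_{x,0}+\mu\,\sigma_{x,0}.
\end{align*}
This linear map depends continuously on $x$. An element of its kernel gives a conformal vector field of degree $k$ on $N_x$, so $P_{x,k}$ is injective for $k\geq3$. Moreover $\sigma_{x,0}\neq0$. Hence, uniformly for $x$ in a compact set,
\begin{align}
\label{eq:P}
\begin{cases}
|V|+|\mu|\leq C_k\,|P_{x,k}(V,\mu)| & \text{if } k\geq3,\\
|\mu|\leq C_k\,(|V|+|P_{x,k}(V,\mu)|) & \text{if } k\leq2.
\end{cases}
\end{align}

Fix two compact sets $K$ and $K'$, each contained in the domain of an adapted frame. Let $f$ be conformal, with $x\in K$ and $f(x)\in K'$. By (N3), the Taylor series of $\kappa_{f(x)}^{-1}\circ f\circ\kappa_x$ can be written
\begin{align*}
\delta_{\lambda_f(x)}\circ A\circ(\id+U_1+U_2+\cdots),
\end{align*}
where $U_k$ has degree $k$. We define a continuous function of $x$ by
\begin{align*}
\rho_f(x)=\max\left(1,\ \lambda_f(x),\ |U_1|,\ |U_2|^{1/2}\right).
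\end{align*}

\begin{lemma}
\label{lem:jets}
There are constants $C$ and $C_k$, independent of $f$ and $x$, such that $|U_k|\leq C_k\,\rho_f(x)^k$ for all $k\geq1$, and $|\nabla\log\lambda_f|(x)\leq C\rho_f(x)$.
\end{lemma}

\begin{proof}
Put $r=1/\rho_f(x)$ and $s=\lambda_f(x)\,r$, so that $r,s\leq1$. In the charts $\kappa_{x,r}$ and $\kappa_{f(x),s}$, the map $f$ reads $A\circ W$, where $W=\id+\sum W_k$ and $W_k=r^kU_k$. By the choice of $r$, we have $|W_1|\leq1$ and $|W_2|\leq1$.

Put $\tau_k=r^k\sigma_{x,k}$ and $\tau_k'=s^kA^*\sigma_{f(x),k}$. These tensors are bounded for each $k$, and $\tau_0=\tau'_0=\sigma_{x,0}$. With $\tau=\sum\tau_k$ and $\tau'=\sum\tau_k'$, the conformality of $f$ gives the identity of formal series
\begin{align*}
DW\,\tau\,{}^t\!DW=\Lambda\cdot\tau'\circ W,\qquad\text{where }\Lambda=\left(\frac{\lambda_f\circ\kappa_{x,r}}{\lambda_f(x)}\right)^2=1+\Lambda_1+\Lambda_2+\cdots.
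\end{align*}
Conjugate this identity by $\delta_\epsilon$ and take the coefficient of $\epsilon^k$, for $k\geq1$. The terms which contain $W_k$ or $\Lambda_k$ add up to $-P_{x,k}(W_k,\Lambda_k)$. So $P_{x,k}(W_k,\Lambda_k)$ is a universal polynomial expression in the $W_l,\Lambda_l$ with $l<k$ and the $\tau_l,\tau'_l$ with $l\leq k$.

By \eqref{eq:P} and induction on $k$, all $W_k$ and $\Lambda_k$ are bounded. This is the first estimate. The second follows because $\Lambda_1$ is the restriction of $2r\,d\log\lambda_f$ to $H_x$.
\end{proof}

\begin{corollary}
\label{cor:jets}
Let $f_j$ be conformal maps, $z_j\in K$ with $f_j(z_j)\in K'$, and $r_j,s_j\in(0,1]$. Assume that $r_j\rho_{f_j}(z_j)$ is bounded, and that $\lambda_{f_j}(z_j)r_j/s_j$ is bounded away from $0$ and $\infty$. Then the jets at $0$ of
\begin{align*}
\kappa_{f_j(z_j),s_j}^{-1}\circ f_j\circ\kappa_{z_j,r_j}
\end{align*}
are bounded at every order, and so are the inverses of their differentials at $0$.
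\end{corollary}

\begin{proof}
The Taylor series of this map is $\delta_{\lambda_{f_j}(z_j)r_j/s_j}\circ A\circ(\id+\sum r_j^kU_k)$. A jet of given order involves only finitely many degrees. The differential of the last factor at $0$ is unipotent.
\end{proof}

\subsection{Uniform limits of conformal maps}

\begin{proposition}
\label{prop:smooth}
Let $\Omega\subset M$ be a connected open set. Let $f_j\in\Conf(M)$ converge locally uniformly on $\Omega$ to a map $f:\Omega\to M$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item The convergence is smooth, and $f$ is a conformal open embedding.
\item The map $f$ is constant, equal to some $y\in M$. There are $y_j\to y$ and $s_j\to0$ such that $\kappa_{y_j,s_j}^{-1}\circ f_j$ converges smoothly on compact sets to a conformal open embedding $\phi:\Omega\to N_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
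We write $\lambda_j$ and $\rho_j$ for $\lambda_{f_j}$ and $\rho_{f_j}$. Let $x_0\in\Omega$, and choose adapted frames near $x_0$ and $f(x_0)$. Take $\epsilon>0$ so small that $K=\overline{B}(x_0,\epsilon)$ is compact and contained in $\Omega$ and in the domain of the first frame, and that for large $j$ the sets $f_j(K)$ lie in a compact subset $K'$ of the domain of the second.

\medskip
\textit{Step 1: the functions $\rho_j$ are uniformly bounded on $B(x_0,\epsilon/2)$.}
Suppose not. Let $x_j$ be a point where $(\epsilon-d(x_0,x))\rho_j(x)$ attains its maximum on $K$, and call this maximum $2R_j$. After extraction, $R_j\to\infty$ and $x_j\to x$. Put
\begin{align*}
r_j=1/\rho_j(x_j),\qquad s_j=\lambda_j(x_j)\,r_j,\qquad y_j=f_j(x_j).
\end{align*}
Then $r_j\to0$, $s_j\leq1$, $y_j\to y:=f(x)$, and $\rho_j\leq2/r_j$ on $B(x_j,R_jr_j)$. By Lemma \ref{lem:jets}, for each $R>0$ there is $C_R$ such that, for large $j$,
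\begin{align}
\label{eq:harnack}
C_R^{-1}\leq\lambda_j\, r_j/s_j\leq C_R\quad\text{on }B(x_j,Rr_j).
\end{align}
The lower bound shows that $f_j(B(x_j,r_j))$ contains $B(y_j,s_j/C_1)$. The diameter of this image tends to $0$ by uniform convergence. Hence $s_j\to0$.

Consider the maps $\Psi_j=\kappa_{y_j,s_j}^{-1}\circ f_j\circ\kappa_{x_j,r_j}$. By (N2) and the upper bound in \eqref{eq:harnack}, they are defined and uniformly bounded on each compact subset of $\R^n$, for large $j$.

Let $t$ range over such a subset, and put $z=\kappa_{x_j,r_j}(t)$. Corollary \ref{cor:jets} bounds the jets of $f_j$ in the charts $\kappa_{z,r_j}$ and $\kappa_{f_j(z),s_j}$. The changes of charts
\begin{align*}
\kappa_{x_j,r_j}^{-1}\circ\kappa_{z,r_j}\qquad\text{and}\qquad\kappa_{y_j,s_j}^{-1}\circ\kappa_{f_j(z),s_j}
\end{align*}
are the exponential charts, at $t$ and $\Psi_j(t)$, of frames which converge smoothly by (N1). So they and their inverses have bounded jets. It follows that all derivatives of $\Psi_j$, and the inverse of $D\Psi_j$, are locally bounded.

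A subsequence of $(\Psi_j)$ thus converges smoothly to a conformal immersion $\Psi:N_x\to N_y$ with $\Psi(0)=0$. Its term of degree $0$ is an isometric isomorphism, by which we identify $N_x$ and $N_y$ with a single group $N$. By Liouville's theorem, $\Psi$ is the restriction of an element of $\Conf(\X_N)$. This element maps $N$ into $N$, so it is a similarity. Since it fixes $0$, it has no term of positive degree.

Therefore the coefficients of $f_j$ at $x_j$ satisfy $r_j|U_1|\to0$ and $r_j^2|U_2|\to0$. We also know that $r_j\to0$ and $r_j\lambda_j(x_j)=s_j\to0$. Hence $r_j\rho_j(x_j)\to0$, whereas this quantity is equal to $1$. This contradiction completes Step 1.

\medskip
\textit{Step 2: conclusion.}
By Step 1 and Lemma \ref{lem:jets}, $\lambda_j$ and $\nabla\log\lambda_j$ are locally bounded on $\Omega$. Fix $z_0\in\Omega$, and put $s_j=\lambda_j(z_0)$ and $y_j=f_j(z_0)$. Since $\Omega$ is connected, $\lambda_j/s_j$ is bounded away from $0$ and $\infty$ on compact sets. We may assume that $(s_j)$ converges.

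If its limit is positive, we apply Corollary \ref{cor:jets} with both scales equal to $1$. A subsequence of $(f_j)$ converges smoothly, and $f$ is a conformal local diffeomorphism.

If $s_j\to0$, then $d(f_j(z),y_j)=O(s_j)$ on compact sets. So $f$ is a constant $y$, and the maps $\kappa_{y_j,s_j}^{-1}\circ f_j$ are locally bounded by (N2). We apply Corollary \ref{cor:jets} with the scales $1$ and $s_j$, and we change charts in the target as in Step 1. A subsequence converges smoothly to a conformal local diffeomorphism $\phi:\Omega\to N_y$.

In both cases the limit is injective, since it is a local diffeomorphism and a $C^1$ limit of injective maps.
\end{proof}

\subsection{Renormalization of the metric}

\begin{proposition}
\label{prop:inessential}
An equicontinuous subgroup $G<\Conf(M)$ is inessential, and its closure in $\Conf(M)$ acts properly.
\end{proposition}

\begin{proof}
The formula $d_G(x,y)=\sup_{f\in G}\hat d(f(x),f(y))$ defines a $G$-invariant distance on $M$. By equicontinuity, it induces the topology of $M$. The isometry group of a connected, locally compact metric space is locally compact and acts properly (van Dantzig and van der Waerden, see \cite{manoussos}). Let $\overline G$ be the closure of $G$ in the isometry group of $d_G$.

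Proposition \ref{prop:smooth} shows that $\overline G\subset\Conf(M)$, and that on $\overline G$ the compact-open topology is the $C^\infty$ topology.

As the action is proper, there is a smooth function $\chi\geq0$ which vanishes identically on no orbit, and whose support meets $\overline G\cdot K$ in a compact set for every compact $K$. The integral $\int_{\overline G}f^*(\chi g)\,df$, taken for a right Haar measure, is a smooth invariant metric in the conformal class.
\end{proof}

\section{Essential actions}
\label{s:essential}

\subsection{Functions of small energy}

The next lemma is a form of the Loewner property of \cite{heinonen_koskela}. We include its proof.

\begin{lemma}
\label{lem:loewner}
Let $c_j$ be paths which stay in a compact subset of $M$ and have diameter at least $\eta>0$. Let $u_j:M\to[0,1]$ be smooth, with $u_j=1$ on $c_j$ and $\E(u_j)\to0$. Then $u_j\to1$ in $L^1_{\mathrm{loc}}$.
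\end{lemma}

\begin{proof}
Fix a small radius $r$, and put $B_k(z)=B(z,2^{-k}r)$. Summing \eqref{eq:poincare} over these balls gives, for $z\in c_j$,
\begin{align*}
1-(u_j)_{B_0(z)}\leq C\sum_{k\geq0}\left(\int_{B_k(z)}|\nabla u_j|^Q\,d\vol\right)^{1/Q}.
\end{align*}
Suppose that the left-hand side is at least $\tau>0$ for every $z\in c_j$. Then each $z\in c_j$ has an index $k$ such that $B_k(z)$ carries energy at least $c\,\tau^Q2^{-k}$, where $c>0$ is a constant.

By the Vitali covering lemma, there is a disjoint family of these balls whose five-fold enlargements cover $c_j$. Since $c_j$ is connected, the sum of the diameters of the enlarged balls is at least $\eta$. Hence $\eta\leq C'\tau^{-Q}\E(u_j)$, which is false for large $j$.

So there are points $z_j\in c_j$ such that $(u_j)_{B_0(z_j)}\to1$. Any two points of a compact set are linked by a chain of small overlapping balls of bounded length. Applying \eqref{eq:poincare} along such chains gives the result.
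\end{proof}

\subsection{North-south dynamics}

We say that a sequence $(f_j)$ in $\Conf(M)$ \textit{stretches at $x$} if there are paths $c_j$ converging to the point $x$, whose images $f_j(c_j)$ stay in a compact set and have diameter bounded below.

\begin{lemma}
\label{lem:stretch}
A subgroup $G<\Conf(M)$ which is not equicontinuous contains a sequence that stretches at some point.
\end{lemma}

\begin{proof}
There are $f_j\in G$, $x_j\to x$ and $\eta>0$ such that $\hat d(f_j(x_j),f_j(x))\geq\eta$. Join $x_j$ to $x$ by a short path. One end of its image is at distance at least $\eta/2$ from the point at infinity, if there is such a point. Follow the image from this end until it has moved by $\eta/4$ for $\hat d$. The corresponding subpaths have the required properties.
\end{proof}

\begin{lemma}
\label{lem:measure}
If $(f_j)$ stretches at $x$, then $f_j^{-1}\to x$ in measure on every compact set.
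\end{lemma}

\begin{proof}
In the chart $\kappa_x$, let $\|t\|$ be a homogeneous norm which is smooth outside $0$. Its horizontal gradient is bounded near $0$ by (N1). Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\epsilon$, put
\begin{align*}
\chi_\epsilon=\vartheta\left(\log\|t\|/\log\epsilon\right).
\end{align*}
This function is supported in $\{\|t\|\leq\epsilon\}$ and equals $1$ on $\{\|t\|\leq\epsilon^2\}$. Its energy is $O(|\log\epsilon|^{1-Q})$.

Choose $\epsilon_j\to0$ slowly enough that $\chi_{\epsilon_j}=1$ on $c_j$. By conformal invariance of the energy, Lemma \ref{lem:loewner} applies to $u_j=\chi_{\epsilon_j}\circ f_j^{-1}$ and the paths $f_j(c_j)$. So $u_j\to1$ in $L^1_{\mathrm{loc}}$. The lemma follows, since the supports of the $\chi_{\epsilon_j}$ shrink to $x$.
\end{proof}

\begin{proposition}
\label{prop:north_south}
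Assume that $(f_j)$ stretches at $x$. After passing to a subsequence, $f_j^{-1}\to x$ locally uniformly on an open set $\Omega$ whose complement has at most one point.
\end{proposition}

\begin{proof}
Suppose that the convergence is not locally uniform on $M$. After extraction, there are a relatively compact neighborhood $O$ of $x$ and points $p_j\to p$ such that $f_j^{-1}(p_j)\notin O$. By Lemma \ref{lem:measure}, there are also points $q_j\to p$ such that $f_j^{-1}(q_j)\to x$.

Join $q_j$ to $p_j$ by a short path, and stop it when its image under $f_j^{-1}$ first leaves $O$. These paths show that $(f_j^{-1})$ stretches at $p$. By Lemma \ref{lem:measure} again, $f_j\to p$ in measure.

If, for this subsequence, uniform convergence failed near a point $p'$, the same argument would give a further subsequence with $f_j\to p'$ in measure. So $p'=p$, and we can take $\Omega=M\setminus\{p\}$.
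\end{proof}

The set $\Omega$ is connected. Applying Proposition \ref{prop:smooth} to $(f_j^{-1})$, we get the following.

\begin{corollary}
\label{cor:chart}
There is a conformal open embedding $\phi:\Omega\to N_x$.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}: embedding into the model algebra}
\label{s:proof}

\subsection{Conformal vector fields near a point}

In a chart $\kappa_z$, a conformal vector field $V$ has a Taylor series $\sum_{k\geq-m}V_k$, where $V_k$ has degree $k$. If $\Lie_V\sigma+\mu\sigma=0$ and $\mu=\sum\mu_k$, then
\begin{align}
\label{eq:linear}
P_{z,k}(V_k,\mu_k)=-\sum_{l\geq1}\left(\Lie_{V_{k-l}}\sigma_{z,l}+\mu_{k-l}\,\sigma_{z,l}\right),
\end{align}
with the convention that $V_k=0$ for $k<-m$ and $\mu_k=0$ for $k<0$.

\begin{lemma}
\label{lem:fields}
Let $p\in M$.
\begin{enumerate}
\item A conformal vector field on $M\setminus\{p\}$ extends smoothly to $M$.
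\item A conformal vector field on $M$ whose Taylor series at $p$ is zero vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:P}, \eqref{eq:linear} and induction, each $|V_k|$ is bounded by a constant times $\sum_{l\leq2}|V_l|$. The terms of degree at most $2$ only involve derivatives of order at most $m+2$. In fixed local coordinates, the ordinary jets of $V$ therefore satisfy
\begin{align*}
|j^kV(z)|\leq C_k\,|j^{m+2}V(z)|.
\end{align*}
The constants depend only on the structure, and are uniform on compact subsets of $M$. In particular they are uniform near $p$.

Take $k=m+3$, and apply Gronwall's lemma to $j^{m+2}V$ along paths. This proves (2). It also shows that $j^{m+2}V$ is bounded on a punctured coordinate ball centered at $p$, since any two of its points are joined in it by a path of bounded length. So all derivatives of $V$ are bounded there, which gives (1).
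\end{proof}

Let $\h$ be a Lie algebra of conformal vector fields on $M$. Let $\h^k$ be the subspace of fields whose Taylor series at $p$ has no term of degree less than $k$. For $V\in\h^k$, equation \eqref{eq:linear} shows first that $\mu_l=0$ for $l<k$, and then that $P_{p,k}(V_k,\mu_k)=0$. So $V_k\in\g_{N_p}$. Taking leading terms thus defines an injective graded map
\begin{align*}
\iota_p:\bigoplus_k\h^k/\h^{k+1}\longrightarrow\g_{N_p}.
\end{align*}
Its source has the same dimension as $\h$, by point (2) of the lemma.

\subsection{Flatness at the last point}

\begin{proposition}
\label{prop:extension}
Let $N$ be a Carnot group and $\phi:M\setminus\{p\}\to N$ a conformal open embedding. Then $\phi$ extends to a conformal open embedding $M\to\X_N$.
\end{proposition}

\begin{proof}
By (N3), the tangent group at each point $z\neq p$ is isometrically isomorphic to $N$. These isomorphisms and their inverses stay bounded as $z\to p$. A limit of them is an isometric isomorphism between $N_p$ and $N$.

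By Lemma \ref{lem:fields}, the fields of $\h=\phi^*\g_N$ extend to $M$. Since $\dim\h=\dim\g_N=\dim\g_{N_p}$, the map $\iota_p$ is onto. In particular its image contains a non-zero infinitesimal translation of degree $-m$, which is a constant vector field. The corresponding field $V\in\h$ does not vanish at $p$.

For a small time, the flow of $V$ maps a small coordinate ball $O$ around $p$ conformally into $M\setminus\{p\}$. Composing with $\phi$, we get a conformal open embedding $\phi':O\to N$. The set $O\setminus\{p\}$ is connected. By Liouville's theorem, there is $\gamma\in\Conf(\X_N)$ such that $\phi=\gamma\circ\phi'$ on this set.

This formula extends $\phi$ to a conformal local diffeomorphism on $M$. The extension is open, and injective outside $p$, so it is injective.
\end{proof}

\begin{remark}
If $\phi(p)\notin N$, then $\phi(p)=\infty$. The nilradical of the algebra of similarities then sits at $p$ in the part of $\g_{N_p}$ of positive degree. This is the counterpart of the singularities of order $2$ in \cite{pecastaing}. It is the reason why only the Carnot groups of rank one type can be compactified.
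\end{remark}

\subsection{End of the proof}
\label{ss:end}

If $\Conf(M)$ is equicontinuous, it is inessential and acts properly, by Proposition \ref{prop:inessential}. Assume that it is not. By Lemma \ref{lem:stretch}, some sequence $(f_j)$ stretches at a point $x$. Put $N=N_x$.

By Corollary \ref{cor:chart} and Proposition \ref{prop:extension}, we can identify $M$ with a connected open subset of $\X_N$. By Liouville's theorem, each $f_j$ extends to an element of $\Conf(\X_N)$. These extensions preserve the closed set $E=\X_N\setminus M$, which does not contain $x$. Hence $f_j^{-1}(e)$ cannot converge to $x$ for any $e\in E$.

If $\X_N=N$, the maps $f_j^{-1}$ are similarities which converge to $x$ on an open set. Their ratios tend to $0$, so they converge to $x$ everywhere. Thus $E$ is empty and $M=N$.

If $\X_N$ is a rank one sphere, the extended sequence still stretches at $x$. Proposition \ref{prop:north_south}, applied to $\X_N$, shows that $E$ has at most one point. So $M$ is the sphere, or the sphere minus a point, which is conformally diffeomorphic to $N$. This proves Theorem \ref{thm:main}. \qed

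\subsection{Proof of Theorem \ref{thm:other}}

In the sub-Finsler case, let $g$ be the Binet--Legendre metric of $F$ on $H$ \cite{matveev_troyanov}. It is smooth, it is naturally attached to $F$, and it is multiplied by $\varphi^2$ when $F$ is multiplied by $\varphi$. Let $\T$ be the function $v\mapsto F(v)/g(v,v)^{1/2}$ on non-zero vectors of $H$. In the almost CR case, define $g$ by $g(v,v)=d\theta(v,Jv)$, and put $\T=J$.

In both cases, the group $G$ under consideration is an essential subgroup of $\Conf(M)$ which preserves $\T$. The expression of $\T$ in an orthonormal frame of $H$ is unchanged when the metric and the frame are rescaled.

By Proposition \ref{prop:inessential} and Lemma \ref{lem:stretch}, we can choose the sequence $(f_j)$ of Section \ref{ss:end} in $G$. The embedding $\phi:\Omega\to N$ is the smooth limit of maps $\phi_j=\kappa_{y_j,s_j}^{-1}\circ f_j^{-1}$, with $y_j\to x$ and $s_j\to0$. Since $f_j$ preserves $\T$, we have $(\phi_j)_*\T=\kappa_{y_j,s_j}^*\T$. By (N1) and the continuity of $\T$ at $x$, the right-hand side converges to a left-invariant field $\T_0$ on $N$. So $\phi_*\T=\T_0$ on $\phi(\Omega)$.

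If $\phi(M)\subset N$, then $\phi(M)=N$ by Section \ref{ss:end}, and we are done. Otherwise $\X_N$ is a sphere $\S$, the point $\infty$ lies in $\phi(M)$, and $\T_0$ extends continuously to $\S$. The field $\T_0$ is invariant under the dilations. Let $w\in\Conf(\S)$ exchange $0$ and $\infty$ and conjugate $\delta_r$ to $\delta_{1/r}$. Then $w^*\T_0$ is invariant under the dilations and continuous at $0$, so it is also left-invariant on $N$.

Hence $\T_0$ is preserved by the two opposite unipotent groups $N$ and $wNw^{-1}$, which generate the identity component of $\Conf(\S)$. The stabilizer of a point $z$ in this component acts on $H_z$ by dilations and by one of the groups $\mathrm{SO}(k)$, $\mathrm{U}(k)$, $\mathrm{Sp}(k)\mathrm{Sp}(1)$, $\mathrm{Spin}(7)$. Each of them is transitive on the unit sphere of $H_z$. In case (1), the norm is therefore Euclidean. In case (2), $\S$ is the boundary of a complex hyperbolic space and $J$ commutes with $\mathrm{U}(k)$. So $J$ is the standard structure or its conjugate, and these are isomorphic.

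Finally, $M$ is $\S$ or the complement of a point in $\S$. In the latter case we move this point to $\infty$ by the identity component of $\Conf(\S)$, and we obtain $N$ with a left-invariant structure. \qed

\end{document}
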